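# Debye's law and the phonon spectrum of anharmonic quantum crystals

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove Debye's law for quantum crystals whose potential energy is a stable harmonic term plus a convex anharmonic term of arbitrary strength. In every dimension $d$, the thermal energy per site in infinite volume is asymptotic to $dA\,T^{d+1}$ as $T\to0$. The constant $A$ is given by Debye's formula, evaluated at the exact elastic constants of the interacting ground state. We also show that the low-lying energy-momentum spectrum in a large box converges, level by level, to that of free phonons.

## 1 Introduction

The thermodynamics of a cold insulating solid is explained in terms of quasiparticles, the phonons. According to Debye [11], the thermal energy is proportional to $T^4$, so that the specific heat is proportional to $T^3$, and the coefficient is determined by the elastic constants.

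For harmonic forces this follows from an explicit diagonalization [22]. For anharmonic forces it does not. Zero-point motion persists at $T=0$, so cooling does not weaken the interaction on the atomic scale, and the elastic constants need not be those of the harmonic approximation. Whether the calorimetric and the elastic Debye constants still agree has been studied in perturbation theory [4, 14, 17]. We know of no proof for an anharmonic crystal with acoustic modes. This paper gives one for convex interactions, without a small parameter.

A central difficulty is to exclude low-lying states that are not made of phonons. For this we use a spectral comparison resembling the one used for the mean-field Bose gas in Napiórkowski's thesis [20] and by Dereziński and Napiórkowski [12]. They embed the physical Hilbert space into a space with exact canonical commutation relations, estimate the Hamiltonian there by a quadratic one, and compare the two spectra by the min-max principle.

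In our problem such an estimate gives the wrong sound velocities. The new step is to apply it to a crystal whose long waves have been given a mass, where wrong constants do no harm. The effect of the mass can be computed from a two-point function.

Section 2 states the results and discusses earlier work. Section 3 contains the proofs, and Section 4 lists some remaining questions.

## 2 Formulation and discussion of the main result

### 2.1 Setup

Fix $d,\nu\ge1$ and a finite set $\mathcal R\subset\mathbb Z^d$ containing the unit vectors $e_1,\dots,e_d$. For $L\ge2$ let
$$\Lambda=(\mathbb Z/L\mathbb Z)^d,\qquad \Lambda^*=\tfrac{2\pi}L\mathbb Z^d\cap\,]-\pi,\pi]^d .$$
A displacement field $u:\Lambda\to\mathbb R^\nu$ has the gradient
$$\nabla u(x)=\big(u(x+r)-u(x)\big)_{r\in\mathcal R}\in\mathcal Y:=(\mathbb R^\nu)^{\mathcal R}.$$
The symbol of $\nabla$ is $\nabla(k)w=((e^{ik\cdot r}-1)w)_r$. Thus $\nabla(k)^*\nabla(k)$ is the scalar
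$$\epsilon(k)=\sum_r|e^{ik\cdot r}-1|^2\ge \frac4{\pi^2}|k|^2,\qquad k\in[-\pi,\pi]^d.$$
A *strain* is a $\nu\times d$ matrix $F$, identified with $(Fr)_r\in\mathcal Y$.

We assume throughout that $V\in C^2(\mathcal Y)$, that $V''$ is polynomially bounded, and that for some constant symmetric matrix $V_0$ and some $\lambda>0$
$$V''\ge V_0,\qquad D_0(k):=\nabla(k)^*V_0\nabla(k)\ge\lambda\,\epsilon(k)\quad\text{for all }k.\tag{2.1}$$
We set $\hbar$, the atomic mass and Boltzmann's constant equal to $1$. The Hamiltonian with the centre of mass removed is
$$H^L(F)=-\tfrac12\Delta_u+\sum_{x\in\Lambda}V\big(F+\nabla u(x)\big)\quad\text{on }L^2(\mathcal X),\qquad\mathcal X=\Big\{u:\sum_xu(x)=0\Big\}.$$
It commutes with the lattice translations $e^{-iy\cdot P}$, where the crystal momentum $P$ takes values in $\Lambda^*$. Its ground state is unique and positive, with energy $E^L(F)$. We omit $F$ when $F=0$.

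Here are two examples. In both, the functions $\phi_r''$ are polynomially bounded and $\inf\phi_r''>0$.

1. Take $\nu=1$ and $V(\eta)=\sum_r\phi_r(\eta_r)$. This includes the Fermi–Pasta–Ulam–Tsingou potential $\frac12t^2+\frac{g_3}3t^3+\frac{g_4}4t^4$ whenever $g_3^2<3g_4$.
2. Take $\nu=d$, $\mathcal R=\{e_i\}\cup\{e_i+e_j:i<j\}$ and $V(\eta)=\sum_r\phi_r(r\cdot\eta_r)$, a network of anharmonic springs. To check (2.1), note that the bond $e_j$ controls $|k_iw_j|$ if $|k_j|\ge|k_i|/2$. Otherwise the bonds $e_i$ and $e_i+e_j$ do.

### 2.2 Elastic constants and phonons

**Proposition 2.1.** *The limit*
$$e(F)=\lim_{L\to\infty}L^{-d}\big(E^L(F)-E^L(0)\big)$$
*exists and is a $C^2$ function of $F$. The symmetric matrix $D(k)$ defined by*
$$w'\cdot D(k)w=e''(0)[w'\otimes k,\,w\otimes k]$$
*satisfies $D(k)\ge\lambda|k|^2$.*

Let $\omega_1(k),\dots,\omega_\nu(k)$ be the eigenvalues of $D(k)^{1/2}$. They are the frequencies of sound waves in a continuum with elastic constants $e''(0)$. The *Debye constant* is
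$$A=-\sum_\alpha\int_{\mathbb R^d}\log\big(1-e^{-\omega_\alpha(k)}\big)\frac{dk}{(2\pi)^d}=\frac{(d-1)!\,\zeta(d+1)}{(2\pi)^d}\sum_\alpha\int_{S^{d-1}}\frac{d\hat k}{\omega_\alpha(\hat k)^d}.\tag{2.2}$$

Let $K^{L,1}(k)\le K^{L,2}(k)\le\dots$ be the eigenvalues of $H^L-E^L$ with momentum $k$, counted with multiplicity.

For $\mathbf n\in\mathbb Z^d$, consider all finite multisets of pairs $(\mathbf n_i,\alpha_i)$ with $\mathbf n_i\in\mathbb Z^d\setminus\{0\}$ and $\sum_i\mathbf n_i=\mathbf n$. The empty multiset is allowed if $\mathbf n=0$. Let $K^1_{\rm ph}(\mathbf n)\le K^2_{\rm ph}(\mathbf n)\le\dots$ be the corresponding energies $\sum_i\omega_{\alpha_i}(\mathbf n_i)$.

### 2.3 Main result

**Theorem 2.2.**

1. *If $\beta\to\infty$ and $L/\beta\to\infty$, at any relative rate, then*
$$L^{-d}\log\operatorname{Tr}e^{-\beta(H^L-E^L)}=\big(A+o(1)\big)\beta^{-d}.$$
2. *For all $\mathbf n\in\mathbb Z^d$ and $j\ge1$,*
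$$\lim_{L\to\infty}\frac L{2\pi}K^{L,j}\Big(\frac{2\pi\mathbf n}L\Big)=K^j_{\rm ph}(\mathbf n).$$
3. *For all $L$ and $k\in\Lambda^*$ we have $K^{L,1}(k)\ge\frac2\pi\sqrt\lambda\,|k|$.*

Let $\mathfrak u^L(T)$ be the Gibbs expectation of $L^{-d}(H^L-E^L)$ at temperature $T=1/\beta$. Let $\mathfrak s^L(T)$ be the entropy per site and $\mathfrak c^L=d\mathfrak u^L/dT$ the specific heat.

**Corollary 2.3 (Debye's law).** *If $T\to0$ and $LT\to\infty$, then*
$$\mathfrak u^L(T)\sim dA\,T^{d+1},\qquad\mathfrak s^L(T)\sim(d+1)A\,T^d,$$
*and, for every fixed $s>1$,*
$$\int_T^{sT}\mathfrak c^L(T')\,dT'\sim\int_T^{sT}d(d+1)A\,T'^{\,d}\,dT'.$$

**Remark 2.4.**

1. The limit includes taking first $\limsup$ or $\liminf$ as $L\to\infty$, and then $T\to0$.
2. For $d=\nu=3$ we have $d(d+1)A=2\pi^2/(5\bar c^{\,3})$, where $\bar c^{\,-3}$ is the mean inverse cube of the sound velocity. For $d=\nu=1$ we have $A=\pi/(6\sqrt{e''(0)})$, the prediction of conformal field theory with central charge one [1].
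3. The law for the specific heat is proved in the integrated form above. We do not prove it pointwise in $T$.

Convex anharmonic lattices were studied classically by Brascamp, Lieb and Lebowitz [7]. For classical gradient fields, Naddaf and Spencer [19] proved a Gaussian scaling limit, and Armstrong and Wu [3] proved that the surface tension is $C^2$. These are the closest results in method. They describe correlations and bulk quantities to leading order, whereas Theorem 2.2(1) identifies a correction of order $T^{d+1}$ to the free energy density.

The rigorous theory of quantum anharmonic crystals deals mainly with confining on-site potentials [2], which break the symmetry responsible for acoustic phonons. The closest result in content is the spin-wave asymptotics of the Heisenberg ferromagnet, due to Correggi, Giuliani and Seiringer [10]. There the ground state and the one-magnon states are explicit.

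### 2.4 Outline of the proof

We add to $H^L$ a mass $m=R/\beta$ acting only on the modes with $|k|\le m$. A comparison with a quadratic Hamiltonian shows that the modified crystal has negligible thermal free energy when $R$ is large (Section 3.2). The comparison combines theorems of Brascamp–Lieb [6] and Caffarelli [8]. The use of Caffarelli's map to compare all eigenvalues is due to E. Milman [18].

Removing the mass changes the free energy by an integral of the two-point function over $|k|\le m$. This integral is itself of order $T^{d+1}$ per site. It is therefore enough to know the two-point function up to a relative error $o(1)$.

We obtain this by homogenization (Sections 3.3–3.7). We use the Langevin coupling of Funaki and Spohn [13] and the Helffer–Sjöstrand representation [15, 19], in a Fourier form similar to that of [9]. Unbounded $V''$ is handled by a gain of integrability, in the spirit of [5].

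## 3 Proofs of the theorem and corollary

### 3.1 Miscellanea

We drop the superscript $L$. Constants $c,C>0$ depend only on the data in Section 2.1 and on a bound for the strains considered. In moment bounds they also depend on the exponent.

Let $\mu_0$ be a centred nondegenerate Gaussian measure on a Euclidean space, and let $\mu$ be a probability measure with $d\mu/d\mu_0$ log-concave. We use two facts.

- **Brascamp–Lieb inequality** [6, Theorem 5.1]. For linear $f$ and $\rho\ge1$,
$$\int\Big|f-\int f\,d\mu\Big|^\rho d\mu\le\int|f|^\rho d\mu_0.$$
- **Caffarelli's theorem** [8], see also [16]. The unique gradient of a convex function that pushes $\mu_0$ forward to $\mu$ is $1$-Lipschitz.

We also use Prékopa's theorem that marginals of log-concave functions are log-concave [6].

The function $V_1(\eta)=V(\eta)-\frac12\eta\cdot V_0\eta$ is convex. Since $\sum_x\nabla u(x)=0$,
$$\sum_xV(F+\nabla u)=\tfrac12u\cdot D_0u+\tfrac12L^dF\cdot V_0F+\sum_xV_1(F+\nabla u).$$
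The last sum is at least $L^dV_1(F)$ by Jensen's inequality.

A *mass* is a bounded even function $M(k)\ge0$ on the momentum torus, acting as a Fourier multiplier. We put $H_M=H+\frac12u\cdot Mu$ and denote its ground state energy by $E_M$.

At most $C(tL)^d$ nonzero $k\in\Lambda^*$ satisfy $|k|\le t$. Hence, for nonincreasing $g\ge0$,
$$\sum_{k\ne0}g(|k|)\le CL^d\int_0^\infty g(t)\,t^{d-1}dt.\tag{3.1}$$

### 3.2 Lower bound on the excitation spectrum

Let $H_{\rm q}$ be $-\frac12\Delta_u+\frac12u\cdot(D_0+M)u$ minus its ground state energy. This is a free boson Hamiltonian on a Fock space. Its one-particle energies at momentum $k\neq0$ are at least $(\lambda\epsilon(k)+M(k))^{1/2}$.

**Lemma 3.1.** *There is an isometry $I$ into this Fock space, commuting with translations, such that $H_M-E_M\ge I^*H_{\rm q}I$. Consequently*
$$0\le\log\operatorname{Tr}e^{-\beta(H_M-E_M)}\le-\nu\sum_{k\ne0}\log\Big(1-e^{-\beta\sqrt{\lambda\epsilon(k)+M(k)}}\Big).\tag{3.2}$$

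*Proof.* Let $\Psi$ and $\Psi_0$ be the normalized positive ground states of $H_M$ and $H_{\rm q}$.

By Mehler's formula, $\Psi_0^{-1}e^{-tH_{\rm q}}\Psi_0$ is a Gaussian convolution followed by a linear change of variables. It therefore preserves log-concavity. So does multiplication by $\exp(-t\sum_xV_1(\nabla u))$. Apply the Trotter formula to $e^{-t(H_M-E_M)}\Psi_0$ and let $t\to\infty$. As in [6], we find that $\Psi/\Psi_0$ is log-concave.

Let $\mathcal T$ be Caffarelli's map from $\Psi_0^2du$ to $\Psi^2du$. Translations are orthogonal maps of $\mathcal X$ that preserve both measures, so by uniqueness they commute with $\mathcal T$. Define the isometry $I(f\Psi)=(f\circ\mathcal T)\Psi_0$. For $f\in C_c^\infty(\mathcal X)$,
$$\langle If\Psi|H_{\rm q}If\Psi\rangle=\tfrac12\int|\partial_u(f\circ\mathcal T)|^2\Psi_0^2\le\tfrac12\int|\partial_uf|^2\Psi^2=\langle f\Psi|(H_M-E_M)f\Psi\rangle .$$
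These vectors form a form core. By the min-max principle, in each momentum sector the $j$th eigenvalue of $H_M-E_M$ is at least that of $H_{\rm q}$. This gives (3.2). ∎

*Proof of Theorem 2.2(3).* Take $M=0$. The distance from $k$ to $2\pi\mathbb Z^d$ is subadditive. Hence any collection of bosons of $H_{\rm q}$ with total momentum $k$ has energy at least $\frac2\pi\sqrt\lambda|k|$. ∎

### 3.3 Euclidean fields

For $\beta\ge1$ and $y\in\mathbb Z^d$, let $\mathbb M$ be the quotient of $\mathbb Z^d\times\mathbb R$ by the lattice generated by $(Le_i,0)$ and $(y,\beta)$. Its characters are labelled by $p=(k,k_0)$ with
$$k\in\Lambda^*,\qquad\beta k_0+k\cdot y\in2\pi\mathbb Z.$$
Let $\mu_0$ be the centred Gaussian measure on real fields without $k=0$ modes whose covariance has the symbol $\mathcal A(p)^{-1}$, where
$$\mathcal A(p)=k_0^2+M(k)+D_0(k).$$
The Feynman–Kac formula gives
$$\operatorname{Tr}\big(e^{-\beta H_M(F)}e^{-iy\cdot P}\big)=Z_0\,e^{-\frac12\beta L^dF\cdot V_0F}\int e^{-\int_{\mathbb M}V_1(F+\nabla u)}\,d\mu_0(u),\tag{3.3}$$
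where $Z_0>0$ is the corresponding harmonic trace. The trace is thus positive and even in $y$. Let $\mu$ be the probability measure defined by the last integral.

We will retain only the modes with $|k_0|\le\Omega$, where $\Omega\geq\pi$. Then $\mu$ lives on a finite-dimensional space $\mathcal K\subset L^2(\mathbb M;\mathbb R^\nu)$. The weights in (3.3) are bounded uniformly in $\Omega$ and converge in $\mu_0$-probability. So the integral and the covariances are recovered as $\Omega\to\infty$.

A choice of $(L,\beta,y,M,F,\Omega)$ will be called a *system*. A sequence of systems is *admissible with strain $F$* if
$$L_n,\ \beta_n,\ \Omega_n\to\infty,\qquad\sup M_n\to0,\qquad F_n\to F.$$
There is no condition on $y_n$.

The field $u$ has mean zero by translation invariance. Let $G(p)>0$ be the symbol of its covariance. The Brascamp–Lieb inequality gives, uniformly over all systems,
$$G(p)\le\mathcal A(p)^{-1},\qquad\int|\nabla u(0)|^\rho\,d\mu\le C\quad(1\le\rho<\infty).\tag{3.4}$$
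For the second bound we used $(\beta L^d)^{-1}\sum_{p:\,k\neq0}\epsilon(k)/(k_0^2+\lambda\epsilon(k))\le C$.

### 3.4 Extended space

We now realize all systems in a single space. Add an auxiliary time $\tau$, and let $W$ be $\mathbb R^\nu$-valued white noise on $\mathbb S=\mathbb Z^d\times\mathbb R^2$. Points of $\mathbb S$ are written $z=(x,t,\tau)$ and points of its dual group $\hat{\mathbb S}$ are written $q=(k,k_0,\varsigma)$. We identify $p$ with $(p,0)$.

Let $\mathcal L$ be the space of square-integrable, possibly vector-valued, functions of $W$. We write $\|\cdot\|_\rho$ for the $L^\rho$ norm of a random variable, and $X^\circ=X-\mathbb EX$. A variable is *local* if it depends only on the noise in a bounded set.

Translations act on $\mathcal L$ by a strongly continuous unitary group $\theta_z=e^{iz\cdot\mathsf Q}$ whose only invariant vectors are the constants. We identify $X$ with the stationary field $X(z)=\theta_zX$.

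For the $n$th system, identify $\mathbb M_n$ with the box of sides $L_n$ and $\beta_n$ centred at the origin. Restricting $W$ gives a white noise $W_n$ on $\mathbb M_n\times\mathbb R$, and hence a subspace $\mathcal L_n\subset\mathcal L$. This subspace carries the periodic translations $\theta^n_z=e^{iz\cdot\mathsf Q_n}$. Along an admissible sequence,
$$\theta_z^nX=\theta_zX\quad\text{for local }X,\text{ bounded }z\text{ and large }n.\tag{3.5}$$

**Lemma 3.2.** *Along an admissible sequence let $\mathcal L_n\ni X_n\to X$ in $\mathcal L$. Let $\psi_n,\psi$ be uniformly bounded matrix-valued functions on $\hat{\mathbb S}$ that vanish at $0$. Suppose that on $\hat{\mathbb S}\setminus\{0\}$ the function $\psi$ is continuous and $\psi_n\to\psi$ locally uniformly. Then $\psi_n(\mathsf Q_n)X_n\to\psi(\mathsf Q)X$.*

*Proof.* We may centre $X_n$ and $X$. Local variables are dense, so (3.5) gives $\theta^n_zX_n\to\theta_zX$. Hence $g(\mathsf Q_n)X_n\to g(\mathsf Q)X$ when $g$ is the Fourier transform of an integrable function. By density this holds for all $g\in C_0(\hat{\mathbb S})$.

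The spectral measure of $X$ has no atom at $0$. Given $\delta>0$, we can therefore choose $g\in C_c(\hat{\mathbb S}\setminus\{0\})$ with $\|X-g(\mathsf Q)X\|_2<\delta$. Then $\|X_n-g(\mathsf Q_n)X_n\|_2<\delta$ for large $n$. Since $\psi_ng\to\psi g\in C_0(\hat{\mathbb S})$ uniformly, the claim follows. ∎

Write $\mu\propto e^{-\mathcal S(u)}du$ on $\mathcal K$. The action $\mathcal S$ is $C^2$ and uniformly convex. Consider the Langevin equation, with the noise projected onto $\mathcal K$:
$$\partial_\tau u=-\mathcal S'(u)+\sqrt2\,W_n .\tag{3.6}$$
Solutions with the same noise approach each other exponentially fast. Sending the initial time to $-\infty$ gives a stationary solution. It has law $\mu$ at each $\tau$ and is a translation covariant function of $W_n$.

By Duhamel's formula, $\eta_n=\nabla u(0)\in\mathcal L_n$ satisfies
$$\eta_n=\eta_n^0-\Gamma_n(\mathsf Q_n)\,V_1'(F_n+\eta_n).\tag{3.7}$$
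Here $\eta^0_n$ is the Gaussian variable obtained by applying the multiplier $g_n$ to $W_n$, and
$$g_n(q)=\sqrt2\,\nabla(k)\big(i\varsigma+\mathcal A(p)\big)^{-1},\qquad\Gamma_n(q)=\nabla(k)\big(i\varsigma+\mathcal A(p)\big)^{-1}\nabla(k)^* .$$
Both are set to zero if $k=0$ or $|k_0|>\Omega_n$.

Let $\Gamma$ be given by the same formula with $M=0$ and $\Omega=\infty$. We call $(\mathcal L,\mathsf Q,\Gamma)$ the *infinite system*.

For $Y\in\mathcal Y\otimes\mathbb C$ put $v=(i\varsigma+\mathcal A)^{-1}\nabla(k)^*Y$. Wherever $\Gamma_n\neq0$, (2.1) gives
$$\operatorname{Re}\langle Y|\Gamma_nY\rangle=\langle v|\mathcal Av\rangle\ge\lambda|\Gamma_nY|^2.\tag{3.8}$$
The same holds for $\Gamma$. In particular $|\Gamma_n|\le1/\lambda$, and Lemma 3.2 applies to $\Gamma_n$ and to $\Gamma_n^*$.

### 3.5 Convergence of the gradient field

**Lemma 3.3.** *In a finite or infinite system, let $a\ge0$ be a square-integrable random symmetric matrix and $Y$ a constant vector. Suppose that $\gamma$ and $a\gamma$ are square integrable and that, for some $p$,*
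$$\gamma=Y-\Gamma_n(p+\mathsf Q_n)(a\gamma)^\circ .\tag{3.9}$$
*Then $\mathbb E\gamma=Y$ and $\lambda\|\gamma-Y\|_2\le\|aY\|_2$.*

*Proof.* Multipliers preserve centred variables, so $\mathbb E\gamma=Y$. By (3.8) and $a\ge0$,
$$\lambda\|\gamma-Y\|_2^2\le-\operatorname{Re}\langle a\gamma|\gamma-Y\rangle\le-\operatorname{Re}\langle aY|\gamma-Y\rangle.\qquad∎$$

**Lemma 3.4.** *Along every admissible sequence with strain $F$, the variables $\eta_n$ converge in all $L^\rho$, $\rho<\infty$. The limit $\eta_F$ depends only on $F$. It satisfies*
$$\eta_F=\eta^0-\Gamma(\mathsf Q)V_1'(F+\eta_F)\tag{3.10}$$
*with $\eta^0$ independent of $F$, and $\|\eta_F-\eta_{F'}\|_2\le C|F-F'|$.*

*Proof.* We first treat $\eta_n^0$. Its squared norm is $(2\pi\beta L^d)^{-1}\sum_p\int|g_n|^2d\varsigma$, and
$$\int|g_n|^2d\varsigma\le\frac C{1+k_0^2},\qquad|g_n|\le\frac C{|\varsigma|}.$$
So, given $\delta>0$, there is $\psi\in C_c(\hat{\mathbb S}\setminus\{0\})$ such that replacing $g_n$ by $\psi g_n$ changes $\eta_n^0$ by at most $\delta$ in $\mathcal L$ for large $n$.

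Choose $\varphi\in C_c(\mathbb S)$ whose Fourier transform has no zero on the support of $\psi$. The modified variable is $(\psi g_n/\hat\varphi)(\mathsf Q_n)$ applied to the local variable $(\varphi*W)(0)$, and it converges by Lemma 3.2. Thus $\eta_n^0$ is a Cauchy sequence. Interlacing two sequences shows that its limit $\eta^0$ is always the same.

Put $\sigma_n=V_1'(F_n+\eta_n)$. By (3.4), along a subsequence $\eta_n\rightharpoonup\eta$ and $\sigma_n\rightharpoonup\sigma$ weakly in $\mathcal L$, and $\eta$ has all moments. Lemma 3.2 for $\Gamma_n^*$ gives $\eta=\eta^0-\Gamma(\mathsf Q)\sigma$.

We now use Minty's monotonicity argument. Convexity gives
$$\langle\sigma_n-V_1'(F+\eta)\,|\,F_n+\eta_n-F-\eta\rangle\ge0,$$
and hence $\liminf\langle\sigma_n|\eta_n-\eta\rangle\ge0$. Let $\tilde\sigma_n$ be the projection of $\sigma$ onto $\mathcal L_n$, and let $\tilde\eta_n=\eta_n^0-\Gamma_n(\mathsf Q_n)\tilde\sigma_n$. Then $\tilde\sigma_n\to\sigma$ and $\tilde\eta_n\to\eta$ strongly. By (3.8),
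$$\lambda\|\eta_n-\tilde\eta_n\|_2^2\le-\langle\sigma_n-\tilde\sigma_n|\eta_n-\tilde\eta_n\rangle=-\langle\sigma_n|\eta_n-\eta\rangle+o(1).$$
So $\eta_n\to\eta$ in $\mathcal L$, and by (3.4) in every $L^\rho$. This proves (3.10) for $\eta$.

Let $\eta,\eta'$ be two such limits, with strains $F,F'$. Then $\gamma=F'+\eta'-F-\eta$ solves (3.9) in the infinite system, with $p=0$, $Y=F'-F$ and
$$a=\int_0^1V_1''(F+\eta+s\gamma)\,ds.\tag{3.11}$$
Lemma 3.3 gives the Lipschitz bound. For $F=F'$ it gives uniqueness, so the whole sequence converges. ∎

### 3.6 Linear response

Let $\mathcal D=\partial_\tau-\partial_t^2+\nabla^*\nabla$, acting componentwise. Its symbol is $i\varsigma+k_0^2+\epsilon(k)$. For a random symmetric matrix $B\ge V_0$ with all moments finite, consider the equation
$$\mathcal D\gamma=\nabla\nabla^*(\gamma-B\gamma),\qquad\gamma\in\mathcal L.\tag{3.12}$$
We require it to hold after the symbols on both sides are multiplied by an arbitrary $\psi\in C_c^\infty(\hat{\mathbb S})$. The resulting operators are convolutions with integrable kernels. They can therefore be applied to $B\gamma$, which lies in $L^\rho$ for every $\rho<2$.

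**Lemma 3.5.** *If $\gamma$ solves (3.12) and $\mathbb E\gamma=0$, then $\gamma=0$.*

*Proof.* We may assume that $\gamma$ is real.

*Step 1: an approximate potential.* For an integer $\ell\ge1$ let $J=(\ell^{-2}+\mathcal D)^{-1}$, and put
$$\chi=J\nabla^*(\gamma-B\gamma),\qquad\bar\gamma=\ell^{-2}J\gamma.$$
Use (3.12) with $\psi/(\ell^{-2}+\mathcal D)$ in place of $\psi$, and let the kernel of $\psi$ run through an approximate identity. This gives the first of the following identities. The second then follows from the definition of $\chi$:
$$\gamma=\nabla\chi+\bar\gamma,\qquad(\ell^{-2}+\partial_\tau-\partial_t^2)\chi=\nabla^*(\bar\gamma-B\gamma).\tag{3.13}$$
Since $\mathbb E\gamma=0$, the spectral theorem gives $\|\bar\gamma\|_2\to0$ as $\ell\to\infty$.

*Step 2: a gain of integrability.* Put $\delta=1/(6(d+3))$ and define exponents by
$$\frac1{\rho_\pm}=\frac12\mp\delta,\qquad\frac1\rho=\frac12-2\delta,\qquad\frac1\kappa=1-3\delta.$$
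Let $\square_\ell=\{-\ell\le x_i,t<\ell,\ -\ell^2\le\tau<\ell^2\}$. For a field $X$, define the random variable
$$[X]_{s,\ell}=\Big(|\square_\ell|^{-1}\int_{\square_\ell}|X(z)|^s\,dz\Big)^{1/s}.$$

The kernel of $J$ is $\mathbb 1_{\tau>0}\,e^{-\tau/\ell^2}h_\tau(x,t)$, where $h_\tau$ is the product of a random walk kernel in $x$ and a Gaussian kernel in $t$. It obeys the standard bounds
$$|\nabla^jh_\tau(x,t)|\le C\tau^{-1/2}(1+\tau)^{-(d+j)/2}\,e^{-c(|x|+|t|)/\sqrt{1+\tau}},\qquad j=0,1.$$
Let $\mathcal J$ be the kernel of $\ell^{-2}J$ or of $\ell^{-1}J\nabla^*$, and tile $\mathbb S$ by translates of $\square_\ell$. Since $\kappa<2$ and $(d+2)\kappa<d+3$, integrating these bounds gives
$$\sum_{\text{tiles}}\|\mathcal J\|_{L^\kappa(\text{tile})}\le C|\square_\ell|^{-3\delta}.$$
We have $1+1/\rho=1/\kappa+1/\rho_-$. Young's inequality on each tile, together with stationarity, therefore gives
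$$\big\|[\mathcal J*X]_{\rho,\ell}\big\|_{\rho_-}\le C\|X\|_{\rho_-}.$$
For an integer $N$, the box $\square_{N\ell}$ consists of $N^{d+3}$ translates of $\square_\ell$. Bounding the $\ell^\rho$ sum over them by the $\ell^{\rho_-}$ sum, we get
$$\big\|[\mathcal J*X]_{\rho,N\ell}\big\|_{\rho_-}\le CN^{3\delta(d+3)}\|X\|_{\rho_-}=CN^{1/2}\|X\|_{\rho_-}.$$

Thus $(N\ell)^{-1}[\chi]_{\rho,N\ell}$ is $O(N^{-1/2})$ in $L^{\rho_-}$, and $[\bar\gamma]_{\rho,N\ell}$ is $O(N^{1/2})$. Hölder's inequality gives
$$[\bar\gamma]^2_{\rho_+,N\ell}\le[\bar\gamma]_{2,N\ell}\,[\bar\gamma]_{\rho,N\ell},$$
and $\mathbb E[\bar\gamma]_{2,N\ell}^2=\|\bar\gamma\|_2^2$. Define
$$\varrho=|\bar\gamma|+(N\ell)^{-1}\sum_{r\in\mathcal R\cup\{0\}}|\chi(\cdot+r)|.$$
If $\ell\to\infty$ and $N\to\infty$ slowly enough, it follows that
$$[\varrho]_{\rho_+,N\ell}\to0\quad\text{in probability.}\tag{3.14}$$

*Step 3: an energy estimate.* Choose a cutoff $0\le\varphi\le1$ that equals $1$ on $\square_{N\ell/4}$ and is supported in $\square_{N\ell/2}$, with
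$$|\nabla\varphi|+|\partial_t\varphi|\le C(N\ell)^{-1},\qquad|\partial_\tau\varphi|+|\partial_t^2\varphi|\le C(N\ell)^{-2}.$$
For a fixed realization, test the second equation in (3.13) with $\varphi^2\chi$ and drop two nonnegative terms. This gives
$$\int\nabla(\varphi^2\chi)\cdot(B\gamma-\bar\gamma)\le C\int_{\square_{N\ell}}\varrho^2 .$$
The computation is justified by mollifying in $(t,\tau)$, because $\chi\in L^{\rho_+}_{\rm loc}$ and $B\gamma\in L_{\rm loc}^{\rho_-}$ almost surely.

We have $\nabla(\varphi^j\chi)=\varphi^j\gamma+O(\varrho)$ for $j=1,2$. Moreover $B\ge V_0$, and (2.1) gives
$$\int\nabla(\varphi\chi)\cdot V_0\nabla(\varphi\chi)\ge\lambda\int|\nabla(\varphi\chi)|^2.$$
Combining these facts,
$$\lambda\int\varphi^2|\gamma|^2\le C\int_{\square_{N\ell}}\varrho\,\big(\varrho+|\gamma|+|B\gamma|\big).$$
By Hölder's inequality with exponents $\rho_\pm$ and (3.14), $[\gamma]^2_{2,N\ell/4}\to0$ in probability. These variables are averages of a stationary integrable field. They are therefore uniformly integrable and have expectation $\|\gamma\|_2^2$. Hence $\gamma=0$. ∎

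Take $B=V''(F+\eta_F)$. Whenever (3.12) has a solution with mean $Y$, define
$$\mathcal C(F)Y=\mathbb E[B\gamma].$$
By Lemma 3.5, this is well defined and linear in $Y$.

**Lemma 3.6.** *Consider an admissible sequence, or a sequence of copies of the infinite system. Let $\gamma_n,a_n,Y_n,p_n$ satisfy the hypotheses of Lemma 3.3. Suppose that $p_n\to0$, $Y_n\to Y$, and $a_n\to V_1''(F+\eta_F)$ in all $L^\rho$, $\rho<\infty$. Then $\mathcal C(F)Y$ is defined and*
$$\mathbb E[(V_0+a_n)\gamma_n]\to\mathcal C(F)Y.$$

*Proof.* By Lemma 3.3, along a subsequence $\gamma_n\rightharpoonup\gamma$ in $\mathcal L$, with $\mathbb E\gamma=Y$. Then $(V_0+a_n)\gamma_n\rightharpoonup B\gamma$ in $L^{3/2}$.

For $|k_0|\le\Omega_n$ the symbols satisfy
$$(\mathcal D+M_n)\Gamma_n=\nabla\nabla^*\big(1+(1-V_0)\Gamma_n\big).$$
So for $\psi\in C_c^\infty(\hat{\mathbb S})$ and large $n$, (3.9) implies
$$\psi(\mathsf Q_n)\,(\mathcal D+M_n)(p_n+\mathsf Q_n)\,\gamma_n^\circ=\psi(\mathsf Q_n)\,(\nabla\nabla^*)(p_n+\mathsf Q_n)\big(\gamma_n-(V_0+a_n)\gamma_n\big)^\circ .$$
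The term with $M_n$ tends to zero in $\mathcal L$. The other multipliers have kernels that converge in $L^1(\mathbb S)$.

Pair the equation with a bounded local variable and pass to the limit using (3.5). Since $\mathcal D$ and $\nabla\nabla^*$ annihilate constants, $\gamma$ solves (3.12). By Lemma 3.5 all subsequences have the same limit. ∎

### 3.7 Elastic constants and the two-point function

*Proof of Proposition 2.1, first assertion.* Let $S(F)=\mathbb E\,V'(F+\eta_F)$. Suppose that $F_n\ne F_n'$ both tend to $F$, and that $(F_n'-F_n)/|F_n'-F_n|\to Y$. Then
$$\gamma_n=\frac{F_n'+\eta_{F_n'}-F_n-\eta_{F_n}}{|F_n'-F_n|}$$
solves (3.9) with $p=0$ and a coefficient of the form (3.11). Lemmas 3.4 and 3.6 give
$$\frac{S(F_n')-S(F_n)}{|F'_n-F_n|}\to\mathcal C(F)Y.$$
Thus $S$ is strictly differentiable at every point. Hence $S\in C^1$ and $S'=\mathcal C$.

Take $y=0$ and $M=0$, and let $Z(F)$ be the right-hand side of (3.3) with the cutoff $\Omega$. With $F_s=F+s(F'-F)$,
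$$-\frac1{\beta L^d}\log\frac{Z(F')}{Z(F)}=\int_0^1ds\int V'(F_s+\nabla u(0))\cdot(F'-F)\,d\mu_{F_s}.$$
For each $L$, choose $\beta\ge L$ and then $\Omega\ge L$ so large that the left-hand side is within $1/L$ of $L^{-d}(E(F')-E(F))$. By Lemma 3.4 and (3.4), the right-hand side tends to $\int_0^1S(F_s)\cdot(F'-F)\,ds$.

So $e$ exists and is $C^2$, and for strains $Y,Y'$
$$e''(F)[Y',Y]=Y'\cdot\mathcal C(F)Y.\tag{3.15}$$
The lower bound on $D$ is proved together with the next lemma. ∎

**Lemma 3.7.** *We have $D(k)\ge\lambda|k|^2$. Moreover, for every $\delta>0$ there is $m_0>0$ with the following property. Let $F=0$, $\Omega=\infty$, $L,\beta\ge1/m_0$ and $\sup M\le m_0^2$. Then, for all $y$ and all characters $p$ with $0<|k|\le m_0$,*
$$(1-\delta)\big(k_0^2+M(k)+D(k)\big)^{-1}\le G(p)\le(1+\delta)\big(k_0^2+M(k)+D(k)\big)^{-1}.$$

*Proof.* First let $\Omega<\infty$ and $|k_0|\le\Omega$. For $h\in\mathcal K$, replace $\mathcal S$ in (3.6) by $\mathcal S-s\langle h|u\rangle$, keeping the same noise. By uniform convexity, the difference quotients in $s$ of the stationary solution are bounded by a deterministic constant. As $s\to0$ they converge to the unique bounded solution of
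$$\partial_\tau\xi+\mathcal S''(u)\xi=h.\tag{3.16}$$
Differentiating the mean of the tilted measure shows that $\mathbb E\xi$ is the covariance operator of $\mu$ applied to $h$.

By linearity we may take $h(z)=e^{ip\cdot z}G(p)^{-1}w$ with $w\in\mathbb C^\nu$. Then $e^{-ip\cdot z}\xi(z)$ is stationary by uniqueness, and its mean is $w$. Put $\gamma=\nabla\xi(0)$ and $a=V_1''(\nabla u(0))$. Since $\gamma$ is bounded, $a\gamma$ is square integrable.

The centred part of (3.16) gives (3.9) with $Y=\nabla(k)w$. The expectation of (3.16) gives
$$\Sigma(p)w=\nabla(k)^*\,\mathbb E[(V_0+a)\gamma],\qquad\text{where }\ \Sigma(p):=G(p)^{-1}-k_0^2-M(k).$$
By (3.4) and Lemma 3.3,
$$\lambda\epsilon(k)\le\Sigma(p)\le C|k|^2.\tag{3.17}$$

Consider an admissible sequence with $p_n\to0$ and $k_n/|k_n|\to\hat k$. Then $\nabla(k_n)w/|k_n|\to i\,w\otimes\hat k$. Lemmas 3.4 and 3.6, together with (3.15), give
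$$|k_n|^{-2}\,\Sigma(p_n)\to D(\hat k).\tag{3.18}$$
Every unit vector $\hat k$ arises in this way, so (3.17) implies $D(\hat k)\ge\lambda$.

We claim that for every $\delta'>0$, if $m_0$ is small enough and $\Omega\ge1/m_0$, then
$$|\Sigma(p)-D(k)|\le\delta'(k_0^2+|k|^2).$$
Otherwise this fails along an admissible sequence with $k_n\to0$. By (3.17), failure forces $|k_{0,n}|\le C'|k_n|$, so $p_n\to0$. Passing to a subsequence, we contradict (3.18).

Since $D(k)\ge\lambda|k|^2$, the lemma follows by inverting and letting $\Omega\to\infty$. ∎

### 3.8 Proof of Theorem 2.2, parts (1) and (2)

Define
$$\Phi(y)=\log\operatorname{Tr}\big(e^{-\beta(H-E)}e^{-iy\cdot P}\big),\qquad\Phi_{\rm ph}(y)=-\sum_{k\in\Lambda^*\setminus\{0\}}\sum_\alpha\log\big|1-e^{-\beta\omega_\alpha(k)-ik\cdot y}\big|.$$
Fix $R\ge1$ and $\delta\in\,]0,1[$, and put
$$m=R/\beta,\qquad M(k)=m^2\,\mathbb 1(|k|\le m).$$
Let $\Phi_M$ be defined like $\Phi$, with $H_M-E_M$ in place of $H-E$. Take $L$ and $\beta$ so large that $L,\beta\ge1/m_0$ and $m\le\min(m_0,1)$, with $m_0$ as in Lemma 3.7.

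*The crystal with a mass.* We have $\lambda\epsilon(k)+M(k)\ge c(|k|+m)^2$. Hence (3.2) and (3.1) give
$$0\le\Phi_M(0)\le Ce^{-cR}(L/\beta)^d.\tag{3.19}$$

*Removing the mass.* Let $G_s$ be the covariance for the mass $sM$. Differentiating the Feynman–Kac formula in $s$ gives
$$\mathcal I(\beta,y):=\log\frac{\operatorname{Tr}(e^{-\beta H}e^{-iy\cdot P})}{\operatorname{Tr}(e^{-\beta H_M}e^{-iy\cdot P})}=\frac{m^2}2\int_0^1ds\sum_{0<|k|\le m}\ \sum_{k_0}\operatorname{tr}G_s(k,k_0).$$
By Lemma 3.7, $|\mathcal I-\mathcal I_{\rm ph}|\le\delta\,\mathcal I_{\rm ph}$, where
$$\mathcal I_{\rm ph}(\beta,y)=\frac12\sum_{0<|k|\le m}\sum_\alpha\sum_{k_0}\log\frac{k_0^2+\tilde\omega_\alpha(k)^2}{k_0^2+\omega_\alpha(k)^2},\qquad\tilde\omega_\alpha=(\omega_\alpha^2+m^2)^{1/2}.$$
The product of the fractions over $k_0$ equals
$$\frac{\cosh\beta\tilde\omega_\alpha-\cos k\cdot y}{\cosh\beta\omega_\alpha-\cos k\cdot y}.$$
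Hence
$$\mathcal I_{\rm ph}=\beta\mathcal E+\sum_{0<|k|\le m}\sum_\alpha\log\frac{|1-e^{-\beta\tilde\omega_\alpha-ik\cdot y}|}{|1-e^{-\beta\omega_\alpha-ik\cdot y}|},\qquad\mathcal E=\frac12\sum_{0<|k|\le m}\sum_\alpha(\tilde\omega_\alpha-\omega_\alpha).\tag{3.20}$$

With $L$ and $m$ fixed, Lemma 3.7 applies equally at every inverse temperature $\beta'\ge\beta$. Dividing $\mathcal I(\beta',0)$ by $\beta'$ and letting $\beta'\to\infty$, we obtain
$$|E_M-E-\mathcal E|\le\delta\,\mathcal E.$$

Next we estimate the terms in (3.20), using (3.1) and $\big|\log|1-z|\big|\le-\log(1-|z|)$. Both $\beta\mathcal E$ and $\mathcal I_{\rm ph}$ are at most $CR^{d+1}(L/\beta)^d$. The sum of logarithms differs from $\Phi_{\rm ph}(y)$ only by terms with frequency at least $c(|k|+m)$, hence by at most $Ce^{-cR}(L/\beta)^d$.

Since $\Phi-\Phi_M=\mathcal I-\beta(E_M-E)$, we conclude that, uniformly in $y$,
$$|\Phi(y)-\Phi_M(y)-\Phi_{\rm ph}(y)|\le C\big(\delta R^{d+1}+e^{-cR}\big)(L/\beta)^d.\tag{3.21}$$

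*Part (1).* The quantity $(\beta/L)^d\Phi_{\rm ph}(0)$ is a Riemann sum for (2.2) with mesh $2\pi\beta/L$. It tends to $A$, because (3.1) controls the singularity at $0$ and the tail. By (3.19) and (3.21),
$$\limsup\big|(\beta/L)^d\,\Phi(0)-A\big|\le C\big(\delta R^{d+1}+e^{-cR}\big).$$
Let $\delta\to0$ and then $R\to\infty$.

*Part (2).* Take $\beta=sL$ with $s>0$ fixed. The ground state of $H_M$ has momentum zero, so
$$|e^{\Phi_M(y)}-1|\le e^{\Phi_M(0)}-1.$$
Therefore (3.19) and (3.21) give $\sup_y|\Phi(y)-\Phi_{\rm ph}(y)|\to0$ as $L\to\infty$.

The frequencies are even and homogeneous of degree one. Hence $e^{\Phi(y)}=\Xi(y/L)+o(1)$ uniformly in $y$, where $\Xi$ is the continuous function
$$\Xi(\vartheta)=\prod_{\mathbf n'\ne0}\prod_\alpha\big(1-e^{-2\pi s\,\omega_\alpha(\mathbf n')-2\pi i\,\mathbf n'\cdot\vartheta}\big)^{-1}.$$
Projecting onto momentum $2\pi\mathbf n/L$, we find
$$\sum_je^{-sLK^{L,j}(2\pi\mathbf n/L)}=L^{-d}\sum_{y\in\Lambda}e^{2\pi i\,\mathbf n\cdot y/L}e^{\Phi(y)}\longrightarrow\int_{[0,1]^d}e^{2\pi i\,\mathbf n\cdot\vartheta}\,\Xi(\vartheta)\,d\vartheta=\sum_je^{-2\pi sK^j_{\rm ph}(\mathbf n)}.$$
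This holds for every $s>0$. By the continuity theorem for Laplace transforms, the rescaled eigenvalue counting functions converge at every continuity point of the limit. Hence each rescaled eigenvalue converges. ∎

### 3.9 Proof of Corollary 2.3

Along any sequence with $\beta\to\infty$ and $L/\beta\to\infty$, put
$$f(s)=(\beta/L)^d\log\operatorname{Tr}e^{-s\beta(H-E)},\qquad s>0.$$
These functions are convex, and they converge to $As^{-d}$ by Theorem 2.2(1). Their derivatives therefore converge as well. Thus
$$T^{-d-1}\mathfrak u(T)=-f'(1)\to dA,\qquad T^{-d}\mathfrak s(T)=f(1)-f'(1)\to(d+1)A.$$
The last assertion follows from $\int_T^{sT}\mathfrak c=\mathfrak u(sT)-\mathfrak u(T)$. ∎

## 4 Summary and outlook

For convex anharmonic crystals, free phonons give both the low-lying spectrum in a large box and the leading low-temperature thermodynamics in infinite volume. Their velocities are fixed by the elastic constants of the interacting ground state. In particular, the calorimetric and elastic Debye constants coincide at every strength of the anharmonicity.

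Three questions remain open. Our proof gives no rate of convergence. A pointwise law for the specific heat would require control of one more derivative in temperature. Finally, we used convexity in both halves of the proof, so potentials that allow defects or melting are not covered.
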